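\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist{nosep}
\setenumerate{label=(\arabic*)}

\newcommand{\bbe}{\mathbb{E}}
\newcommand{\bbf}{\mathbb{F}}
\newcommand{\bbk}{\mathbb{K}}
\newcommand{\bbn}{\mathbb{N}}
\newcommand{\bbq}{\mathbb{Q}}
\newcommand{\bbr}{\mathbb{R}}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\mfc}{\mathfrak{c}}
\newcommand{\mcb}{\mathcal{B}}
\newcommand{\mcf}{\mathcal{F}}
\newcommand{\mch}{\mathcal{H}}
\newcommand{\mcm}{\mathcal{M}}
\newcommand{\mcp}{\mathcal{P}}
\newcommand{\mct}{\mathcal{T}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Mul}{\operatorname{Mul}}
\newcommand{\coker}{\operatorname{coker}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
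\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\begin{document}
\title{Singular homology and weak homotopy types of subsets of Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we show that finite covering dimension places no restriction on singular homology. Combining infinite sums of Whitehead products in a shrinking wedge of $2$-spheres with a rigidity theorem for tensors in infinitely many variables, we prove that (1) every sphere $S^n$ is weakly homotopy equivalent to a subset of $\bbr^{13}$ of dimension at most $6$, (2) every sequence of abelian groups is the singular homology of a metrizable space of dimension at most $8$, and (3) such a sequence is the singular homology of a subset of $\bbr^{17}$ if and only if each group has cardinality at most the continuum.
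\end{abstract}

\tableofcontents

\section{Introduction}

The \textit{$2$-dimensional earring space} $\bbe$ is the shrinking wedge of a sequence of $2$-spheres: the spheres share one point, and each neighborhood of that point contains almost all of them. It is a $2$-dimensional compact subset of $\bbr^3$. Barratt and Milnor \cite{BM} discovered that its singular homology is nevertheless uncountable in every degree $n\geq 2$. Their example raises the question of what the dimension of a space does say about its singular homology and its weak homotopy type.

The Barratt--Milnor classes are infinite sums of Whitehead products. One such class comes with uncountably many others, in infinitely many degrees, since one may vary the coefficients and lengthen the products. It is therefore natural to expect that a metrizable space whose singular homology is as small as that of $S^n$ must have dimension at least $n$. We show that this expectation is false.

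In the lowest dimensions there are strong restrictions. Curtis and Fort \cite{CF} proved that one-dimensional separable metric spaces have no singular homology above degree one, and Cannon, Conner, and Zastrow \cite{CCZ} proved that planar sets are aspherical. Work in higher dimensions has concentrated on shrinking wedges. Eda and Kawamura \cite{EK} computed the first non-trivial homotopy group of the earring spaces. Brazas described the effect of the fundamental group on the higher homotopy groups of a shrinking wedge \cite{BrWedge}, developed the calculus of infinite sums of Whitehead products \cite{BrWh}, and computed the \v{C}ech homotopy groups of the earrings \cite{BrCech}. Conner, Herfort, Kent, and Pave\v{s}i\'{c} \cite{CHKP} showed that the spherical classes above the dimension of an earring form cotorsion groups. On the side of realization, Virk \cite{Virk} and Prze\'{z}dziecki \cite{Prz} obtained every countable group as the fundamental group of a compact subset of $\bbr^4$. We know of no example in the literature, for any $n$, of a metrizable space of dimension less than $n$ with the weak homotopy type of $S^n$.

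For comparison, recall how one prescribes the homology of a CW-complex. Starting with a space that carries the desired classes, one removes each unwanted spherical class by attaching a cell along it. Over a field, cells attached along linearly independent classes create no new homology, because a sphere has only one reduced homology class.

This argument breaks down in several places when the dimension must stay bounded. In place of a cell, we could attach a cone over a copy of $\bbe$ that carries the unwanted class. However, the other homology classes of that copy may then kill classes we wish to keep, or reappear one degree higher. Removing the classes that reappear calls for cones over cones, and the dimension grows at each repetition. In addition, the groups to be removed are not free, so over $\bbz$ there is no basis along which to attach anything.

To get around these difficulties, we let the self-maps of $\bbe$ act on its homology. With field coefficients, this homology embeds in a space of tensors in infinitely many variables, taken modulo finite sums of products. For instance, a class of degree $3$ is an infinite matrix modulo matrices of finite rank. Most of our work goes into Theorem \ref{isolation}. It provides, in each degree, a tuple of classes that generates that degree and that is, up to scalars, the \textit{only} solution of a finite system of linear equations whose coefficients are self-maps of $\bbe$. Such a system can be used as a cell. It removes exactly one class, and the classes it creates lie in fresh copies of $\bbe$, where they can be removed in turn without raising the dimension. We do this over $\bbq$ and over each $\bbf_p$, and combine the results using $\bbz=\ker(\bbq\to\bbq/\bbz)$. Our main results are the following. Dimension always means covering dimension, and $\mfc$ is the cardinality of the continuum.

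\begin{theorem}\label{mainthm}
For every $n\geq 1$, there is a subset $X\subseteq\bbr^{13}$ with $\dim X\leq 6$ and a weak homotopy equivalence $S^n\to X$.
\end{theorem}

\begin{theorem}\label{homologythm}
Let $G_1,G_2,G_3,\dots$ be arbitrary abelian groups. There is a path-connected metrizable space $X$ with $\dim X\leq 8$ such that
\[H_n(X;\bbz)\cong G_n\quad\text{for all }n\geq 1,\]
and $X$ is simply connected if $G_1=0$. One may take $X\subseteq\bbr^{17}$ if and only if $|G_n|\leq\mfc$ for all $n$.
\end{theorem}

Thus every sequence of homology groups that occurs for a path-connected separable metric space already occurs in $\bbr^{17}$. We record some immediate consequences.

\begin{example}
There is a subset of $\bbr^{13}$ that is $99$-connected and whose only non-zero reduced homology group is $H_{100}\cong\bbz$. There is a subset of $\bbr^{17}$ with the integral homology groups of $\mathbb{RP}^{\infty}$.
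\end{example}

The Hurewicz theorem gives the following statement about homotopy groups.

\begin{corollary}
If $n\geq 2$ and $G$ is an abelian group with $|G|\leq\mfc$, then there is an $(n-1)$-connected subset $X\subseteq\bbr^{17}$ with $\pi_n(X)\cong G$.
\end{corollary}

Theorem \ref{mainthm} does not extend to all homotopy types, since it fails for tori (Remark \ref{torus}). Our construction chooses bases of vector spaces of dimension $\mfc$, and it does not produce compact examples.

\section{Preliminaries and Notation}

Throughout, $\bbn=\{0,1,2,\dots\}$, homology is singular, and $k$ is one of the fields $\bbq$ or $\bbf_p$. Maps and homotopies are based, except in Section \ref{models}. A \textit{finite complex} is a finite connected CW-complex based at a vertex. A \textit{bouquet} is a finite wedge of spheres of dimension at least $2$. We say that one map \textit{factors through} another if it does so up to homotopy.

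\subsection{Wedges of spheres and infinite concatenations}

We use the following classical facts; see \cite{Whitehead}.
\begin{itemize}
\item (Bott--Samelson) If $W$ is any wedge of simply connected spheres, then $H_*(\Omega W)$, with coefficients in $\bbz$ or $k$, is the tensor algebra on the classes of the spheres.
\item (Samelson) The Hurewicz map $h:\pi_{m+1}(Y)=\pi_m(\Omega Y)\to H_m(\Omega Y)$ takes Whitehead products to graded commutators, up to sign.
\item (Hilton--Milnor) If $W$ is a bouquet and $b:S^{d(b)}\to W$ ranges over the basic Whitehead products, then multiplying the maps $\Omega b$ gives a homotopy equivalence from the weak product $\prod_b\Omega S^{d(b)}$ to $\Omega W$. Only finitely many $b$ have a given dimension.
\item (James) The suspension of a finite product of spaces $\Omega S^d$, $d\geq 2$, is homotopy equivalent to a wedge of simply connected spheres.
\item (Serre) The homotopy groups of spheres are finitely generated. Hence, for a finite complex $K$, the skeletal filtration shows that $[K,\Omega S^d]$ is polycyclic. In particular, its subgroups are finitely generated.
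\end{itemize}
We also use the comparison theorem \cite{Zeeman}: a map of simply connected spaces that induces an isomorphism on $H_*(\Omega(-);k)$ induces one on $H_*(-;k)$.

An \textit{alphabet} is a countable set $I$. Let $\bbe(I)$ be the shrinking wedge of $2$-spheres indexed by $I$, that is, the one-point compactification of $I\times\bbr^2$. It is simply connected \cite{EK}. Put $\bbe=\bbe(\bbn)$ and $\bbe_{\geq i}=\bbe(\{i,i+1,\dots\})$. Let $r_i:\bbe\to\bbe_{\geq i}$ collapse the other spheres. We write $r_i$ for $\Omega r_i$ as well.

Any maps $v_i:Z\to\Omega\bbe_{\geq i}$, $i\in\bbn$, have a continuous infinite concatenation $\prod_i v_i:Z\to\Omega\bbe$. Concatenating homotopies shows that its class depends only on the classes $[v_i]\in[Z,\Omega\bbe_{\geq i}]$. The next lemma is an elementary form of the infinite factorizations in \cite{EK,BrSeq}. We write $\alpha^-$ for the reverse of a loop $\alpha$.

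\begin{lemma}\label{telescope}
Given $f:K\to\Omega\bbe$, define $f_i=(r_if)\cdot(r_{i+1}f)^-:K\to\Omega\bbe_{\geq i}$. Then $r_{i+1}f_i$ is null-homotopic and $f\simeq\prod_if_i$. If all the maps $f_i:K\to\Omega\bbe_{\geq i}$ factor through one map $u:K\to\Pi$, then so does $f$.
\end{lemma}

\begin{proof}
The first claim is clear. After reparameterization, $\prod_if_i$ is $f\cdot\prod_{i\geq1}\bigl((r_if)^-\cdot r_if\bigr)$, and the $i$-th factor here is null-homotopic in $\Omega\bbe_{\geq i}$. If $f_i\simeq v_iu$ for all $i$, then $f\simeq(\prod_iv_i)u$.
\end{proof}

\subsection{Tensors and substitutions}

Let $A_m(I)$ be the module of arbitrary formal sums of words of length $m$ in non-commuting letters $x_i$, $i\in I$. The coefficients lie in $k$ unless we specify $\bbz$. Concatenation of words makes $A(I)=\bigoplus_mA_m(I)$ a graded algebra. Brackets denote graded commutators. For finite $I$, we have $A(I)=H_*(\Omega\bbe(I))$. In general, the retractions onto finite subwedges define an algebra homomorphism
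\[t:H_*(\Omega\bbe(I))\to A(I).\]
We call $th(f)$ the \textit{tensor} of $f\in\pi_m(\Omega\bbe(I))$.

\begin{definition}
A \textit{substitution} $\phi$ from $I$ to $J$ is a rule $x_i\mapsto\sum_{j}a_{ij}x_j$ with $a_{ij}\in\bbz$ such that, for each $j$, only finitely many $a_{ij}$ are non-zero. It induces an algebra homomorphism $\phi:A(I)\to A(J)$.
\end{definition}

An expression such as $\phi+\phi'$ always means the sum of the induced linear maps.

Every substitution is realized by a map $|\phi|:\bbe(I)\to\bbe(J)$. On the $i$-th sphere, take the possibly infinite sum of maps of degree $a_{ij}$ to the $j$-th sphere, omitting those with $a_{ij}=0$. The projection of $|\phi|$ to a finite subwedge is constant on all but finitely many spheres. Therefore $|\phi|$ is continuous and $t\circ(\Omega|\phi|)_*=\phi\circ t$.

\subsection{Metrizable and Euclidean models}\label{models}

For an infinite cardinal $\kappa$, let $\mcm(d,\kappa)$ be the class of spaces that are homotopy equivalent to a metrizable space of dimension at most $d$ and weight at most $\kappa$. For metrizable $Z$, let $cZ$ be the \textit{metric cone}. This is $Z\times(0,1]$ together with a vertex, whose basic neighborhoods are obtained by adding the sets $Z\times(0,\epsilon)$ to it. The space $cZ$ is metrizable.

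\begin{lemma}\label{cylinder}
If $Z\in\mcm(d-1,\kappa)$ and $X_0,X_1\in\mcm(d,\kappa)$, then the double mapping cylinder of any maps $X_0\leftarrow Z\to X_1$ lies in $\mcm(d,\kappa)$.
\end{lemma}

\begin{proof}
By homotopy invariance, we may assume the three spaces are metrizable with the stated dimensions and weights. Let $X$ be the double mapping cylinder and $u:X\to[0,1]$ its height function. The projections to $X_0$, $X_1$, and $Z$, with cone coordinates $1-u$, $u$, and $\min(u,1-u)$, give an injection $X\to cX_0\times cX_1\times cZ$. Let $X'$ be its image. It is metrizable of weight at most $\kappa$. It is the union of the closed subspaces $X_0$, $X_1$, and $Z\times[1/n,1-1/n]$, $n\geq 3$. The product theorem and the countable sum theorem \cite{EngDim} give $\dim X'\leq d$.

Let $\varrho:[0,1]\to[0,1]$ send the first third to $0$ and the last third to $1$. Reparameterizing the height by $\varrho$ gives a continuous map $X'\to X$. The linear homotopy from the identity to $\varrho$ induces continuous homotopies on both $X$ and $X'$. Thus $X\to X'$ is a homotopy equivalence.
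\end{proof}

The lemma applies to mapping cones and suspensions. It also shows that, for $d\geq1$, a wedge of at most $\kappa$ well-pointed spaces in $\mcm(d,\kappa)$ lies in $\mcm(d,\kappa)$.

\begin{lemma}\label{euclid}
Every $X\in\mcm(d,\mfc)$ admits a weak homotopy equivalence to a subset of $\bbr^{2d+1}$ of dimension at most $d$.
\end{lemma}

\begin{proof}
We may assume that $X$ is metrizable of dimension at most $d$ and weight at most $\mfc$. Let $\Gamma$ be the Cantor set and $\Gamma^\delta$ the same set with the discrete topology. By Kowalsky's theorem \cite[4.4.9]{EngGT}, $X$ embeds in the countable power of the hedgehog $c\Gamma^\delta$. A map from a simplex to $c\Gamma$ is also continuous as a map to $c\Gamma^\delta$. Indeed, its $\Gamma$-coordinate is locally constant where defined, and the two cones have the same neighborhoods of the vertex. So we have a continuous injection $X\to(c\Gamma)^{\bbn}$ such that every singular simplex in the image comes from a singular simplex in $X$.

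Pasynkov's factorization theorem \cite[Section 4.2]{EngDim} states that a map from a normal space $X$ to a metrizable space $Y$ is a composition $X\to X'\to Y$, where the first map is onto, $X'$ is metrizable, $\dim X'\leq\dim X$, and the weight of $X'$ is at most that of $Y$. Apply it to our injection. Then $X\to X'$ is a bijection on singular simplices and hence a weak homotopy equivalence. Since $X'$ is separable, it embeds in $\bbr^{2d+1}$ by the Menger--N\"obeling theorem.
\end{proof}

\section{The algebra $A$ and its quotient $Q$}

\subsection{Decomposable tensors}

Fix an alphabet $I$ and omit it from the notation. For $0\leq a<m$, set
\[F_a=\sum_{1\leq c\leq a}A_cA_{m-c}\subseteq A_m,\qquad D_m=F_{m-1},\qquad Q_m=A_m/D_m.\]
Here $A_cA_{m-c}$ consists of \textit{finite} sums of products. In particular, $F_0=0$ and $D_1=0$. Substitutions preserve these subspaces.

For a word $u$ and $y\in A$, define the \textit{contractions} $u\backslash y$ and $y/u$ as follows. The coefficient of a word $w$ in $u\backslash y$ is the coefficient of $uw$ in $y$, and its coefficient in $y/u$ is that of $wu$ in $y$. Extend the definitions to finite linear combinations $u$ of words.

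The next two lemmas are close to known facts. Chirvasitu and Hong \cite{CH} proved that graded inverse limits such as $A$ are free algebras, using Cohn's weak algorithm. Commutative analogues, with derivatives in place of contractions, appear in \cite{ESS,Snowden}.

\begin{lemma}\label{filtration}
Let $1\leq a<m$, let $f_1,\dots,f_r\in A_a$ be linearly independent modulo $D_a$, and let $y'\in F_{a-1}\subseteq A_m$. There are finite combinations $u_1,\dots,u_r$ of words of length $a$ with $u_l\backslash f_{l'}=\delta_{ll'}$ and $u_l\backslash y'=0$. Consequently, multiplication induces an isomorphism
\[Q_a\otimes A_{m-a}\cong F_a/F_{a-1}.\]
\end{lemma}

\begin{proof}
Let $U_c$ be the vector space with basis the words of length $c$, so that $A_c=U_c^*$. Write $y'$ as a finite sum $\sum_\nu e_\nu h_\nu$ with $1\leq\deg e_\nu<a$. The map
\[\bigoplus_\nu A_{a-\deg e_\nu}\to A_a,\qquad (g_\nu)\mapsto\sum_\nu e_\nu g_\nu\]
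is the transpose of a linear map $U_a\to\bigoplus_\nu U_{a-\deg e_\nu}$. Its image $N$ is therefore the annihilator of the kernel $U'$ of that linear map. Since $N\subseteq D_a$, the $f_l$ restrict to independent functionals on $U'$. Choose $u_l\in U'$ dual to them. For every word $w$ of length $m-a$, we have $y'/w\in N$. Thus $u_l\backslash y'=0$.

The multiplication map is well defined and onto. It is injective because $u_l\backslash(\sum_{l'}f_{l'}g_{l'}+y')=g_l$.
\end{proof}

\begin{lemma}\label{subalgebra}
If $\mcb\subseteq A$ is a graded subalgebra closed under both contractions, then $\mcb_m\cap D_m=\sum_{0<a<m}\mcb_a\mcb_{m-a}$.
\end{lemma}

\begin{proof}
Let $y\in\mcb_m\cap F_a$ with $a\geq1$. Write $y=\sum_lf_lg_l+y'$, where $y'\in F_{a-1}$, the $f_l\in A_a$ are independent modulo $D_a$, and the $g_l\in A_{m-a}$ are independent. Choose combinations of words $v_l$ with $g_{l'}/v_l=\delta_{ll'}$. Then $y/v_l$ lies in $\mcb$ and is congruent to $f_l$ modulo $D_a$. After changing $y'$, we may therefore assume $f_l\in\mcb$. By Lemma \ref{filtration}, $g_l=u_l\backslash y\in\mcb$. Hence $y'\in\mcb_m\cap F_{a-1}$, and we finish by induction on $a$.
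\end{proof}

\subsection{Doublings}

A \textit{doubling} of a vector space consists of endomorphisms $\lambda_0,\lambda_1,\lambda_0^*,\lambda_1^*$ with $\lambda_e^*\lambda_{e'}=\delta_{ee'}$. The following observation is in the spirit of Pirashvili's vanishing lemma \cite{Pir} for maps from an additive functor to a tensor product.

\begin{lemma}\label{doubling}
If $N$ and $N'$ are vector spaces over any field, each with a doubling, then $1-\lambda_0\otimes\lambda_0-\lambda_1\otimes\lambda_1$ is injective on $N\otimes N'$.
\end{lemma}

\begin{proof}
If $\beta\in N\otimes N'$ has rank $r$, then $(\lambda_0\otimes\lambda_0)\beta+(\lambda_1\otimes\lambda_1)\beta$ has rank $2r$.
\end{proof}

A \textit{doubling of an alphabet} $I$ is a pair of injections $\lambda_0,\lambda_1:I\to I$ with disjoint images. We regard them as substitutions, and let $\lambda_e^*$ send $x_{\lambda_e(i)}$ to $x_i$ and all other letters to $0$. This gives doublings of $A_m$ and $Q_m$ for $m\geq1$.

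\begin{corollary}\label{patterns}
Let $y\in D_m(I)$.
\begin{enumerate}
\item If $I$ has a doubling and $y=\lambda_0y+\lambda_1y$, then $y=0$.
\item Suppose $I=I'\sqcup I''$, where $I'$ and $I''$ have doublings $\lambda'$ and $\lambda''$, each extended by the identity on the other part. If $y=\lambda'_0y+\lambda'_1y=\lambda''_0y+\lambda''_1y$, then in every word of $y$ the letters from $I'$ form an initial or a terminal segment.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) If $y\in F_a$ with $a\geq1$, its class in $Q_a\otimes A_{m-a}$ vanishes by Lemma \ref{doubling}. Descending on $a$ gives $y=0$.

(2) The \textit{pattern} of a word records which positions hold letters from $I'$. The spaces $A_m$, $F_a$, and $Q_m$ split as finite direct sums over patterns, and the substitutions respect this splitting. So we may assume that $y$ has a single pattern, not of the stated form. For each $1\leq a<m$, one of $I',I''$ then occurs both among the first $a$ positions and among the last $m-a$. Its doubling gives doublings of the relevant summands of both $Q_a$ and $A_{m-a}$. Now argue as in (1) to get $y=0$.
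\end{proof}

\subsection{The repetition operator $\sigma$}

Let $\wh I=\bbn\times I$, and identify $I$ with the block $\{0\}\times I$. Let $s$ be the substitution $x_{n,i}\mapsto x_{n+1,i}$. Let $\varpi$ fix the letters of $I$ and send all other letters to $0$. For $m\geq1$, define
\[\sigma:A_m(I)\to A_m(\wh I),\qquad\sigma u=\sum_{n\geq0}s^nu.\]
Then $(1-s)\sigma u=u=\varpi\sigma u$. A substitution $\phi$ from $I$ to $J$ acts block by block as a substitution $\wh\phi$ from $\wh I$ to $\wh J$, and $\wh\phi\sigma=\sigma\phi$. Corollary \ref{patterns}(1), applied to the doubling $(n,i)\mapsto(2n+e,i)$, gives
\begin{equation}\label{repeat}
\sigma u\in D_m(\wh I)\ \Longrightarrow\ u=0.
\end{equation}
Thus blockwise equations for $\sigma u$ modulo $D$ are exact equations for $u$. The next theorem shows that two equations modulo $D$ force a tensor to have the form $\sigma u$.

\begin{theorem}[Rigidity]\label{rigidity}
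Suppose $I$ has a doubling, and set $\mu=1-\wh\lambda_0-\wh\lambda_1$. If $m\geq1$ and $y\in A_m(\wh I)$ satisfies
\[(1-s-\varpi)y\in D_m(\wh I)\quad\text{and}\quad\mu y\in D_m(\wh I),\]
then $y\equiv\sigma u$ modulo $D_m(\wh I)$ for some $u\in A_m(I)$.
\end{theorem}

\begin{proof}
Write $A,D,Q$ for the spaces associated with $I$ and $\wh A,\wh D,\wh Q$ for those associated with $\wh I$. For $b\geq1$, we have $\wh A_b=V[[s]]$, where $V$ consists of the formal sums of words of length $b$ with at least one letter in block $0$. In particular, $1-s$ is injective on $\wh A_b$. Consider
\[\Psi:\wh D_m\oplus D_m\to\wh D_m,\qquad\Psi(e,v)=(1-s)e+v.\]
This map commutes with $\mu$. We claim that $\mu$ is injective on $\coker\Psi$.

Granting the claim, put $\delta=(1-s-\varpi)y$. Then $\mu\delta=\Psi(\mu y,-\varpi\mu y)$, so $\delta=\Psi(e,v)$ for some $e$ and $v$. Hence $(1-s)(y-e)=u$, where $u=\varpi y+v\in A_m$. This gives $y-e=\sigma u$, as required.

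To prove the claim, filter $\Psi$ by the subspaces $F_a$. Fix $1\leq a<m$ and put $b=m-a$. By Lemma \ref{filtration}, the corresponding graded piece is
\[\Psi_a:\wh G\oplus G\to\wh G,\qquad(e,v)\mapsto(1-s\otimes s)e+v,\]
where $\wh G=\wh Q_a\otimes\wh A_b$ and $G=Q_a\otimes A_b$. By the snake lemma, it suffices to show that each $\Psi_a$ is injective and that $\mu$ is injective on each $\coker\Psi_a$.

The space $\wh G$ embeds in $(\wh Q_a\otimes V)[[s]]$, where $s\otimes s$ raises the order of a power series. So $1-s\otimes s$ is injective. To describe its cokernel, let
\[\bbk=k(s),\qquad N=\wh Q_a\otimes_{k[s]}\bbk,\qquad M=\wh A_b[s^{-1}]=V((s)).\]
On the cokernel, $s\otimes1$ and $1\otimes s$ are inverse to each other. The cokernel is therefore $\wh Q_a[s^{-1}]\otimes_{k[s,s^{-1}]}M$, with scalars acting on the first factor through $s\mapsto s^{-1}$. Since $M$ is a $\bbk$-vector space, this equals $N\otimes_{\bbk}M$, with the same convention.

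The map $Q_a\otimes k[s]\to\wh Q_a$ is injective, because the substitution that keeps only block $n$ recovers the coefficient of $s^n$. Hence $N_0=Q_a\otimes\bbk$ embeds in $N$. Also, $M_0=A_b\otimes\bbk$ embeds in $M$, since $A_b\subseteq V$. We obtain inclusions
\[G\ \subseteq\ G\otimes\bbk=N_0\otimes_{\bbk}M_0\ \subseteq\ N_0\otimes_{\bbk}M\ \subseteq\ N\otimes_{\bbk}M.\]
Thus $\Psi_a$ is injective, and $\coker\Psi_a$ has a filtration with quotients
\[Q_a\otimes_k\bigl(A_b\otimes_k(\bbk/k)\bigr),\qquad N_0\otimes_{\bbk}(M/M_0),\qquad(N/N_0)\otimes_{\bbk}M.\]
The substitutions $\wh\lambda_e$ and $\wh\lambda_e^*$ commute with $s$ and preserve block $0$. They induce doublings of all six tensor factors. By Lemma \ref{doubling}, $\mu$ is injective on each of the three quotients, and hence on $\coker\Psi_a$.
\end{proof}

\section{The homology of $\Omega\bbe$ and $\bbe$}

In this section, we embed the homology of $\bbe$ in $Q$, compatibly with substitutions. The idea of detecting homology classes by the failure of a tensor to have finite rank goes back to \cite{BM}.

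\subsection{Factoring maps through bouquets}

\begin{lemma}\label{uniform}
Let $K$ be a finite complex, and let $c\in H_n(K;k)$, $n\geq1$, be primitive (possibly zero). There is a finite product $\Pi$ of spaces $\Omega S^d$, $d\geq2$, and a map $u:K\to\Pi$ with $u_*c=0$ that has the following property. If $W$ is a bouquet and $g:K\to\Omega W$ satisfies $g_*c=0$, then $g$ factors through $u$.
\end{lemma}

\begin{proof}
Since $c$ is primitive, $g\mapsto g_*c$ is a homomorphism on $[K,\Omega S^d]$. Its kernel is finitely generated, and is trivial for $d>\dim K+1$. Let the components of $u$ be finite generating sets of these kernels. The class $u_*c$ is primitive and projects to zero in each factor, so it is zero.

Given $g$, the Hilton--Milnor theorem writes it as a finite product of maps $\Omega b\circ g_b$. Each $g_b$ is the composition of $g$ with a map $\Omega W\to\Omega S^{d(b)}$, so $(g_b)_*c=0$. Thus $g_b$ is a word in the components of $u$. The classes that factor through $u$ form a subgroup of $[K,\Omega W]$, and this subgroup contains $g$.
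\end{proof}

\begin{proposition}\label{factor}
Let $f:K\to\Omega\bbe$ be a map from a finite complex.
\begin{enumerate}
\item There are a bouquet $W$ and maps $w:W\to\bbe$ and $g:K\to\Omega W$ with $f\simeq\Omega w\circ g$.
\item If $r_1f$ is null-homotopic, we may take $W=S^2\vee W'$ and $w=id\vee w'$, where $w':W'\to\bbe_{\geq1}$ and the projection of $g$ to $\Omega W'$ is null-homotopic.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $n=\dim K$. The case $n=0$ is trivial. Assume that (1) holds in dimensions less than $n$.

For a space $Y$, let $\Phi(Y)$ be the homotopy fiber of $S^2\vee Y\to Y$. It is the union of $S^2\times\Omega Y$ and the contractible path space of $Y$ along $\Omega Y$. Collapsing the path space gives a natural weak equivalence $\Phi(Y)\to S^2\wedge(\Omega Y)_+$, as in \cite{Gray}. This uses only that $S^2$ is well pointed.

Take $Y=\bbe_{\geq1}$, and choose a CW-approximation $L\to\Omega Y$ with one vertex. Under the hypothesis of (2), the adjoint $\Sigma K\to S^2\vee Y$ of $f$ lifts to $\Phi(Y)$. By cellular approximation, the lift comes from $S^2\wedge K'_+$ for a finite subcomplex $K'\subseteq L$ of dimension at most $n-1$. By induction, $K'\to\Omega Y$ factors through $\Omega w'$ for a map $w':W'\to Y$ from a bouquet. So the lift factors through $\Phi(W')\to\Phi(Y)$. This proves (2).

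For arbitrary $f$, apply (2) to each map $f_i:K\to\Omega\bbe_{\geq i}$ of Lemma \ref{telescope}. By Lemma \ref{uniform} with $c=0$, all the $f_i$ factor through one map $u:K\to\Pi$. Hence $f$ does too. Its adjoint factors through $\Sigma\Pi$, which is equivalent to a wedge of simply connected spheres. The image of $\Sigma K$ lies in a finite subwedge, which proves (1).
\end{proof}

Let $\mcp=H_*(\Omega\bbe;k)$ and $\mcp'=H_*(\Omega\bbe_{\geq1};k)\subseteq\mcp$. We write $x_0\in\mcp_1$ for the class of the first sphere.

\begin{corollary}\label{generated}
The algebra $\mcp$ is generated by the classes $h(f)$, $f\in\pi_*(\Omega\bbe)$. It is also generated by $x_0$ and $\mcp'$.
\end{corollary}

\begin{proof}
Every homology class is carried by a map $f$ from a finite complex. For the first statement, apply Proposition \ref{factor}(1). For the second, write $f\simeq f_0\cdot r_1f$ and apply Proposition \ref{factor}(2) to $f_0$.
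\end{proof}

\subsection{The injectivity of $t$}

\begin{proposition}\label{injective}
The homomorphism $t:\mcp\to A(\bbn)$ is injective.
\end{proposition}

\begin{proof}
Let $n\geq 1$, and suppose $t$ is injective in degrees less than $n$. By Corollary \ref{generated}, the kernel of $(r_1)_*$ in degree $n$ is spanned by products $c_0x_0c_1\cdots x_0c_r$, where $r\geq1$ and the $c_l\in\mcp'$ have degree less than $n$. Sort the words of $A_n$ by the positions of $x_0$. Since $k^X\otimes k^Y\to k^{X\times Y}$ is injective for any sets $X,Y$, the induction hypothesis shows that $t$ is injective on this kernel. The same holds for $(r_{i+1})_*$ on $H_n(\Omega\bbe_{\geq i};k)$.

Now let $c\in\mcp_n$ with $t(c)=0$. The reduced coproduct of $c$ vanishes in every finite subwedge, so it is zero by the induction hypothesis. Taking a large finite subcomplex of a CW-approximation, we find $f:K\to\Omega\bbe$ and a primitive class $\wt c\in H_n(K;k)$ with $f_*\wt c=c$. With $f_i$ as in Lemma \ref{telescope},
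\[(f_i)_*\wt c=(r_i)_*c-(r_{i+1})_*c.\]
Both $t$ and $(r_{i+1})_*$ annihilate this class, so it is zero.

It follows that $f_i$ factors as $K\to K_i\to\Omega\bbe_{\geq i}$, where $K_i$ is a finite complex and the first map annihilates $\wt c$. Apply Proposition \ref{factor}(1) to the second map. Then Lemma \ref{uniform} shows that all the $f_i$ factor through one map $u$ with $u_*\wt c=0$. By Lemma \ref{telescope}, so does $f$. Therefore $c=0$.
\end{proof}

\subsection{The graded group $H$}

Put $H_{[m]}=H_{m+1}(\bbe;\bbz)$ and $H=\bigoplus_{m\geq1}H_{[m]}=\wt H_*(\bbe;\bbz)$. We call $m$ the \textit{weight}.

\begin{theorem}\label{embedding}
The group $H$ is torsion-free, and $H_{[m]}\otimes k$ is spanned by the Hurewicz classes of elements $f\in\pi_{m+1}(\bbe)$. There is an injection
\[\bar t:H_{[m]}\otimes k\to Q_m(\bbn)\]
that sends the Hurewicz class of $f$ to the class of its tensor and satisfies $\bar t\circ|\phi|_*=\phi\circ\bar t$ for every substitution $\phi$.
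\end{theorem}

\begin{proof}
Regard $\mcp$ as a subalgebra of $A$. By Corollary \ref{generated} and symmetry, for each $i$ it is generated by $x_i$ and by elements that do not involve $x_i$. Hence $\mcp$ is closed under contractions. By Lemma \ref{subalgebra}, its space of indecomposables embeds in $\bigoplus_m Q_m$.

Choose classes $h(f)$ that form a basis of the indecomposables. They define a map $W\to\bbe$ from a wedge of spheres such that $H_*(\Omega W;k)\to\mcp$ is onto. Suppose its kernel has a non-zero element of least degree $m$. Write it as $\sum_le_lg_l$ with distinct generators $e_l$ and non-zero $g_l$, and let $a$ be the largest degree of an $e_l$. If $a=m$, then the generators of degree $m$ are dependent modulo $D_m$, which is false. If $a<m$, then Lemma \ref{filtration} shows that $g_l$ lies in the kernel whenever $\deg e_l=a$. This contradicts the choice of $m$.

Thus $H_*(\Omega W;k)\cong\mcp$, and the comparison theorem gives $H_*(W;k)\cong H_*(\bbe;k)$. In particular, Hurewicz classes span $\wt H_*(\bbe;k)$. So reduction $H_*(\bbe;\bbz)\to H_*(\bbe;\bbf_p)$ is onto for every $p$, which shows that $H$ is torsion-free and $H\otimes k=\wt H_*(\bbe;k)$. Finally, the homology suspension $\mcp_m\to H_{m+1}(\bbe;k)$ is onto with kernel the decomposables, because this holds for $W$. It defines $\bar t$, and its naturality gives the last assertion.
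\end{proof}

\section{The classes $\zeta_j$}

\subsection{The tensors $z_\tau$}

Let $\Mul_j$ be the span of the words in $x_1,\dots,x_j$ that use each letter exactly once. Let $\mct_j$ be the finite set of formal bracketings of these $j$ letters, taken in any order. Evaluating the commutators in $\tau\in\mct_j$ gives an element $\bar\tau\in\Mul_j$ with integer coefficients. Let $\Lie_j$ be the $\bbz$-span of these elements.

For $\tau\in\mct_j$, let $\mcf(\tau)$ be the family of the index sets of its sub-bracketings, including the singletons and $\{1,\dots,j\}$. The alphabet $I_\tau$ consists of the pairs $(l,\mathbf n)$, where $1\leq l\leq j$ and $\mathbf n$ assigns a number $n_S\in\bbn$ to each $S\in\mcf(\tau)$ that contains $l$. We call $l$ the \textit{color} of the letter. For $p\in\Mul_j$, define
\[p^\tau=\sum_{\mathbf n\in\bbn^{\mcf(\tau)}}p(x_{1,\mathbf n},\dots,x_{j,\mathbf n})\in A_j(I_\tau),\]
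where $\mathbf n$ is restricted as appropriate in each letter. Put $z_\tau=\bar\tau^{\,\tau}$.

For $j=1$, we have $z_\tau=\sum_nx_n$. If $\tau=[\tau',\tau'']$, then
\[I_\tau=\bbn\times(I_{\tau'}\sqcup I_{\tau''})\quad\text{and}\quad z_\tau=\sigma[z_{\tau'},z_{\tau''}].\]
By induction, $z_\tau$ and $\sigma z_\tau$ are the tensors of nested infinite sums of Whitehead products. A bijection $\bbn\times\bbn\cong\bbn$ shows that $\sigma z_\tau$ is obtained from $z_\tau$ by renaming letters.

\begin{proposition}\label{span}
Modulo $D_m$, the tensor of any $f\in\pi_m(\Omega\bbe)$ is an integer combination of elements $\phi z_\tau$, where $\tau\in\mct_m$ and $\phi$ is a substitution.
\end{proposition}

\begin{proof}
We use integer coefficients. Let $L_m(I)\subseteq A_m(I)$ be the group generated by the elements $\phi z_\tau$. Let $L_m^+(I)$ be generated by $L_m(I)$ and, if $m/2$ is an odd integer, the squares of elements of $L_{m/2}(I)$. It suffices to show that $th(f)\in L^+_m(\bbn)$.

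The formula $[z_{\tau'},z_{\tau''}]=\varpi z_{[\tau',\tau'']}$ shows that $L$ is closed under brackets. So is $L^+$, since $[y^2,w]=[y,[y,w]]$ when $y$ has odd degree.

Suppose that subsets $I_n\subseteq I$ contain each element of $I$ only finitely often. We claim that $\sum_ny_n\in L_m^+(I)$ whenever $y_n\in L_m^+(I_n)$, and likewise for $L$. Expand each $y_n$ in generators, and sort the terms by sign and by type. There are finitely many types. A sum $\sum_n\phi_nz_\tau$ equals $\phi(\sigma z_\tau)$, where $\phi$ is the substitution given by $\phi_n$ on block $n$. This proves the claim for $L$. Sums of squares are then handled by the identity
\[\sum_ny_n^2=\Bigl(\sum_ny_n\Bigr)^2-\sum_n\Bigl[y_n,\sum_{n'>n}y_{n'}\Bigr],\]
which holds in odd degrees.

We now use induction on $m$. By Lemma \ref{telescope}, $th(f)=\sum_ith(f_i)$. So it suffices to treat the case where $r_1f$ is null-homotopic. By Proposition \ref{factor}(2) and the Hilton--Milnor theorem, $f$ is then a finite sum of classes $\Omega b\circ\alpha$. Here $\alpha\in\pi_m(\Omega S^d)$, $d\leq m+1$, and $b:S^d\to\bbe$ is an iterated Whitehead product of the first sphere, which occurs at least once, and of classes in $\pi_*(\bbe_{\geq1})$. The tensors of the latter classes have degree less than $m$. Hence $th(b)\in L^+$. The class $h(\alpha)$ is primitive in $H_*(\Omega S^d;\bbz)=\bbz[x]$. It is therefore a multiple of $x$, or of $x^2$ with $\deg x$ odd. Thus $th(f)\in L^+$.
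\end{proof}

\subsection{Equations that determine the $z_\tau$}

\begin{lemma}\label{scalar}
Let $\theta:\Lie_j\to\Mul_j$ be additive and commute with permutations of the letters, where $\Mul_j$ has coefficients in $k$. Suppose that whenever $\tau=[\tau',\tau'']\in\mct_j$, the letters of $\tau'$ form an initial or a terminal segment in every word of $\theta(\bar\tau)$. Then there is $c\in k$ with $\theta(w)=cw$ for all $w$.
\end{lemma}

\begin{proof}
The case $j=1$ is clear, so let $j\geq2$. For multilinear Lie elements $w$ in $x_2,\dots,x_j$, the hypothesis gives a unique expression
\[\theta[x_1,w]=x_1\theta'(w)+\theta''(w)x_1.\]
The maps $\theta'$ and $\theta''$ are additive and commute with permutations. They also satisfy the hypothesis on segments. To see this, apply $\theta$ to the identity
\[[x_1,[w',w'']]=[[x_1,w'],w'']\pm[w',[x_1,w'']]\]
for bracketings $w',w''$. In any word on the right, the letters of $w'$ form an initial or terminal segment once $x_1$ is deleted.

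By induction, $\theta'$ and $\theta''$ are scalars. After subtracting a scalar map from $\theta$, we have $\theta[x_1,w]=\gamma wx_1$ for some $\gamma\in k$. By symmetry, $\theta[x_l,w]=\gamma wx_l$ for every $l$ and every multilinear Lie element $w$ in the other letters. The Jacobi identity shows that $\Lie_j$ is spanned by the brackets $[x_{l_1},[x_{l_2},\dots[x_{l_{j-1}},x_1]\dots]]$, in which $l_1\neq1$. So no word in the image of $\theta$ ends in $x_1$. This forces $\gamma=0$, and hence $\theta=0$.
\end{proof}

Fix $j$. We use the following substitutions on $I_\tau$, for $\tau\in\mct_j$.
\begin{itemize}
\item For $S\in\mcf(\tau)$ and $e\in\{0,1\}$, $\lambda_{S,e}$ replaces $n_S$ by $2n_S+e$ in the letters with color in $S$, and fixes the others.
\item $\Delta_l$ sends each letter $x$ of color $l$ to $\lambda_{\{l\},0}x+\lambda_{\{l\},1}x$, and fixes the others.
\item $\epsilon$ sends $x_{l,\mathbf 0}$ to $x_l$ and all other letters to $0$. Its target alphabet is $\{1,\dots,j\}$.
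\item $\nu$ fixes the letters with $n_{\{1,\dots,j\}}=0$ and sends the others to $0$.
\end{itemize}
Consider the following finite system of conditions on $(u_\tau)\in\bigoplus_{\tau\in\mct_j}A_m(I_\tau)$.
\begin{enumerate}[label=(E\arabic*)]
\item $u_\tau=\lambda_{S,0}u_\tau+\lambda_{S,1}u_\tau$ for all $S\in\mcf(\tau)$.
\item $u_\tau=\Delta_lu_\tau$ for $1\leq l\leq j$.
\item $\sum_\tau c_\tau\epsilon u_\tau=0$, where $(c_\tau)$ ranges over a basis of the group of integer relations $\sum_\tau c_\tau\bar\tau=0$.
\item $g\epsilon u_\tau=\epsilon u_{g\tau}$ for every permutation $g$ of $x_1,\dots,x_j$.
\item $\nu u_\tau\in D_m$, if $j\geq2$.
\end{enumerate}
The system does not depend on $m$ or $k$.

\begin{proposition}\label{exact}
For $m=j$, the solutions of (E1)--(E5) are the scalar multiples of $(z_\tau)$. For all other $m\geq1$, the only solution is zero.
\end{proposition}

\begin{proof}
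The definitions show that $(z_\tau)$ satisfies (E1)--(E4). Also, $\nu z_\tau=[z_{\tau'},z_{\tau''}]\in D_j$.

Let $(u_\tau)$ be a solution. Apply (E1) with $S=\{l\}$. The coefficient of a word with no letter of color $l$ equals twice itself, so it is zero. Moreover, in each word of $u_\tau$, the indices $n_{\{l\}}$ all have the same parity. If some word had two letters of color $l$, then $\Delta_lu_\tau$ would contain a word of mixed parity, contrary to (E2). So every word of $u_\tau$ has exactly one letter of each color. In particular, we may assume $m=j$.

For any $S$, condition (E1) now says that the coefficient of a word is zero unless its indices $n_S$ have the same parity. In that case, the coefficient is unchanged when each $n_S$ is replaced by $\lfloor n_S/2\rfloor$. Repeating this step shows that the indices $n_S$ must be equal, and that the coefficient does not depend on their common value. Hence $u_\tau=p_\tau^{\,\tau}$, where $p_\tau=\epsilon u_\tau\in\Mul_j$.

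By (E3) and (E4), the rule $\theta(\bar\tau)=p_\tau$ defines an additive map on $\Lie_j$ that commutes with permutations. If $\tau=[\tau',\tau'']$, then (E1) and (E5) allow us to apply Corollary \ref{patterns}(2) to $\nu u_\tau\in D_j(I_{\tau'}\sqcup I_{\tau''})$. So $\theta$ satisfies the hypothesis of Lemma \ref{scalar}, and $u_\tau=cz_\tau$ for a single $c\in k$.
\end{proof}

\subsection{Isolating a homology class}

Let $R$ be the integral monoid ring of the monoid of based self-maps of $\bbe$. Then $H$ is a left $R$-module, and the action preserves weight. Both $R$ and $H$ have cardinality at most $\mfc$.

\begin{theorem}\label{isolation}
For every $j\geq1$, there are integers $q_j$ and $r_j$, a $q_j\times r_j$ matrix $\rho_j$ over $R$, and $\zeta_j\in(H_{[j]})^{r_j}$ such that the following hold for $k=\bbq$ and for every $k=\bbf_p$.
\begin{enumerate}
\item The kernel of $\rho_j:(H\otimes k)^{r_j}\to(H\otimes k)^{q_j}$ is one-dimensional and is spanned by $\zeta_j$.
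\item The elements $\psi\zeta_j$, where $\psi$ is a row of length $r_j$ over $R$, form a subgroup that spans $H_{[j]}\otimes k$.
\end{enumerate}
\end{theorem}

\begin{proof}
Identify each of the infinite alphabets $\wh I_\tau$ and $\bbn\times\{1,\dots,j\}$ with $\bbn$. Let $r_j=|\mct_j|$. Let the $\tau$-coordinate of $\zeta_j$ be the Hurewicz class of a map with tensor $\sigma z_\tau$. Since $z_\tau=\varpi\sigma z_\tau$, statement (2) follows from Theorem \ref{embedding} and Proposition \ref{span}.

Impose the following equations on $(y_\tau)\in\bigoplus_\tau Q_m(\wh I_\tau)$:
\begin{itemize}
\item $(1-s-\varpi)y_\tau=0$;
\item the equations (E1)--(E4), with each substitution $\phi$ replaced by $\wh\phi$;
\item $\wh\nu\varpi y_\tau=0$, if $j\geq2$.
\end{itemize}
Realizing each substitution by a self-map of $\bbe$ turns these equations into a matrix $\rho_j$ over $R$. By Theorem \ref{embedding}, it remains to find their solutions in $Q$.

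The tuple $(\sigma z_\tau)$ is a solution, and it is non-zero by \eqref{repeat}. Conversely, let $(y_\tau)$ be a solution. For $S=\{1,\dots,j\}$, the maps $\lambda_{S,e}$ form a doubling of $I_\tau$. So Theorem \ref{rigidity} shows that $y_\tau$ is the class of $\sigma u_\tau$ for some $u_\tau\in A_m(I_\tau)$. By \eqref{repeat}, the $u_\tau$ satisfy (E1)--(E4) exactly. The last equation gives (E5). Now apply Proposition \ref{exact}.
\end{proof}

\section{Main Results}

\subsection{Complexes of free $R$-modules}

A \textit{free complex} will mean a chain complex $C$ of free right $R$-modules of cardinality at most $\mfc$. A matrix over $R$ acts on columns by left multiplication, so $\rho_j$ is a homomorphism $R^{r_j}\to R^{q_j}$. For a fixed field $k$, write $\mch_i(C)=H_i(C\otimes_RH\otimes k)$. These spaces are graded by weight.

\begin{lemma}\label{killing}
Let $C=(C_1\to C_0)$ be a free complex and $V\subseteq\mch_0(C)$ a graded subspace. By adding basis elements, we can enlarge $C$ to a free complex $C'=(C_1'\to C_0')$ such that the inclusion induces isomorphisms
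\[\mch_1(C)\cong\mch_1(C')\quad\text{and}\quad V\cong\mch_0(C').\]
\end{lemma}

\begin{proof}
Choose a graded complement $V'$ of $V$ and a homogeneous basis $(v_\alpha)$ of $V'$. Let $j=j(\alpha)$ be the weight of $v_\alpha$. By Theorem \ref{isolation}(2), after rescaling, $v_\alpha$ is represented by $\psi_\alpha\zeta_j$ for a homomorphism $\psi_\alpha:R^{r_j}\to C_0$. For each $\alpha$, add a summand $R^{r_j}$ to $C_1$ and a summand $R^{q_j}$ to $C_0$. Define the differential on the first of these summands to be $(\psi_\alpha,\rho_j)$. Call the result $C^+$.

Consider a chain $(c,(y_\alpha))$ of degree $1$ in $C^+\otimes_RH\otimes k$. By Theorem \ref{isolation}(1), its boundary lies in $C_0\otimes_RH\otimes k$ exactly when $y_\alpha=a_\alpha\zeta_{j(\alpha)}$ for scalars $a_\alpha$. The boundary then represents $\sum_\alpha a_\alpha v_\alpha$ in $\mch_0(C)$. Hence the kernel of $\mch_0(C)\to\mch_0(C^+)$ is $V'$. If the chain is a cycle, then all $a_\alpha$ vanish. Thus $\mch_1(C^+)=\mch_1(C)$.

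Repeat the construction with $C^+$ and the image of $V$, and let $C'$ be the union of the resulting sequence. The conclusion follows because homology commutes with direct limits.
\end{proof}

The next proof is a chain-level form of the usual arithmetic fracture argument.

\begin{proposition}\label{complex}
For every $j\geq1$, there is a free complex $C=(C_2\to C_1\to C_0)$ such that the homology of $C\otimes_RH$ is a single copy of $\bbz$, in degree $1$ and weight $j$.
\end{proposition}

\begin{proof}
Write $\zeta=\zeta_j$ and $r=r_j$. Apply Lemma \ref{killing} to $\rho_j:R^r\to R^{q_j}$ with $k=\bbq$ and $V=0$. Lower the degrees by one to obtain a free complex $E=(E_0\to E_{-1})$. Then $R^r$ is a summand of $E_0$, and the homology of $E\otimes_RH\otimes\bbq$ is $\zeta\otimes\bbq$, in degree $0$.

For each prime $p$, apply the lemma to $0\to R^r$ with $k=\bbf_p$ and $V=\bbf_p\zeta$. We obtain $E^p=(E^p_1\to E^p_0)$ with $R^r\subseteq E^p_0$. The chain map $\bbz\zeta\to E^p\otimes_RH$ is a homology isomorphism modulo $p$. Its cone is a complex of torsion-free groups that is acyclic modulo $p$, and hence modulo every power of $p$. Therefore the homology of $E^p\otimes_RH\otimes\bbz/p^\infty$ is $\zeta\otimes\bbz/p^\infty$, in degree $0$.

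The composition $E_0\to R^r\to E_0^p$ defines a chain map $\chi_p:E\to E^p$, since $E_1=0$ and $E^p_{-1}=0$. Choose countable free resolutions $P$ of $\bbq$ and $P^p$ of $\bbz/p^\infty$ over $\bbz$, in degrees $0$ and $1$. Lift $\bbq\to\bbq/\bbz=\bigoplus_p\bbz/p^\infty$ to a chain map $(\beta_p):P\to\bigoplus_pP^p$. Let $C$ be the mapping cone of
\[(\chi_p\otimes\beta_p):E\otimes P\to\bigoplus_pE^p\otimes P^p.\]
The source lies in degrees $-1,0,1$ and the target in degrees $0,1,2$. So $C$ is a free complex in degrees $0,1,2$. Since $H$ is torsion-free, after tensoring with $H$ we may replace the resolutions by the groups they resolve. The induced map on homology is then the surjection $\zeta\otimes\bbq\to\zeta\otimes\bbq/\bbz$, in degree $0$ and weight $j$. Its kernel is $\bbz$, and the long exact sequence of the cone completes the proof.
\end{proof}

\subsection{Realizing complexes and a proof of Theorem \ref{mainthm}}

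\begin{proposition}\label{spheres}
For every $n\geq5$, there is a well-pointed, simply connected space $X_n\in\mcm(6,\mfc)$ with the integral homology of $S^n$.
\end{proposition}

\begin{proof}
Attach a whisker to the wedgepoint of $\bbe$, as is done for the wedge summands in \cite{BrWedge}, and base the resulting space $Y$ at the free end. Self-maps of $\bbe$ extend to $Y$ by the identity on the whisker. The reduced double suspension $B=\Sigma^2Y$ is a well-pointed, simply connected, compact metrizable space of dimension $4$. Moreover, $\wt H_*(B)=H$, with weight $m$ in degree $m+3$.

For every space $Z$, the set $[B,Z]$ is an abelian group. Precomposition with doubly suspended self-maps of $Y$ makes it a right $R$-module, naturally in $Z$. For a free $R$-module $N$ with a chosen basis, let $|N|$ be the ordinary wedge of copies of $B$ indexed by that basis. Sending basis elements to inclusions gives an $R$-linear map $N\to[B,|N|]$. A homomorphism $d:N'\to N$ therefore determines a homotopy class $|d|:|N'|\to|N|$, which induces $d\otimes1$ on $\wt H_*(|N'|)=N'\otimes_RH$. Naturality shows that this construction respects composition.

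Let $C_2\xrightarrow{d_2}C_1\xrightarrow{d_1}C_0$ be the complex of Proposition \ref{complex} for $j=n-4$. Since $|d_1|\circ|d_2|$ is null-homotopic, $|d_1|$ extends to a map from the mapping cone $Z$ of $|d_2|$ to $|C_0|$. Let $X_n$ be the mapping cone of this extension. It is well pointed, and it is simply connected by van Kampen's theorem. Lemma \ref{cylinder} gives
\[|C_i|\in\mcm(4,\mfc),\qquad Z\in\mcm(5,\mfc),\qquad X_n\in\mcm(6,\mfc).\]

The space $X_n$ has a filtration by cofibrations with successive quotients $|C_0|$, $\Sigma|C_1|$, and $\Sigma^2|C_2|$. The first page of the resulting homology spectral sequence is $C\otimes_RH$, with the given differentials up to sign. By Proposition \ref{complex}, the second page is a single copy of $\bbz$, in total degree $1+(j+3)=n$.
\end{proof}

For $0\leq n\leq4$, put $X_n=S^n$.

\begin{proof}[Proof of Theorem \ref{mainthm}]
For $n\geq5$, the Hurewicz theorem gives a map $S^n\to X_n$ that induces an isomorphism on integral homology. Both spaces are simply connected, so this map is a weak homotopy equivalence. For $n\leq 4$, use the identity. Compose with the weak homotopy equivalence of Lemma \ref{euclid}, taking $d=6$.
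\end{proof}

\subsection{Arbitrary homology groups}

\begin{proof}[Proof of Theorem \ref{homologythm}]
Let $\kappa$ be the supremum of $\mfc$ and the cardinals $|G_n|$. For each $n\geq1$, choose an exact sequence
\[0\to\bigoplus_{J'}\bbz\to\bigoplus_J\bbz\to G_n\to0\]
with $|J|,|J'|\leq\kappa$. Maps from a suspension can be added, so there is a map $\bigvee_{J'}\Sigma X_{n-1}\to\bigvee_J\Sigma X_{n-1}$ that induces the given injection on $H_n$. Its mapping cone $M_n$ is path connected, and its reduced homology is $G_n$, concentrated in degree $n$. For $n\geq2$, it is simply connected. If $G_1=0$, we take $M_1$ to be a point.

By Lemma \ref{cylinder}, we have $\Sigma X_{n-1}\in\mcm(7,\kappa)$ and $M_n\in\mcm(8,\kappa)$. Hence $\bigvee_nM_n$ is homotopy equivalent to a metrizable space of dimension at most $8$, and this space has the required homology. If $\kappa=\mfc$, Lemma \ref{euclid} replaces it with a subset of $\bbr^{17}$ of dimension at most $8$.

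Conversely, a separable metric space has at most $\mfc$ singular simplices. Its homology groups therefore have cardinality at most $\mfc$.
\end{proof}

\begin{remark}\label{torus}
A weak homotopy type can force a large dimension. Let $T^n$ be the $n$-torus, and suppose $f:T^n\to X$ is a weak homotopy equivalence with $X$ metrizable. Then $Z=f(T^n)$ is a Peano continuum. By \cite[Theorem 4.4]{CC}, every point of $Z$ has a neighborhood whose loops lie in the kernel of $\pi_1(Z)\to\pi_1(X)\cong\bbz^n$. This kernel therefore defines a regular covering of $Z$, which is classified by a map $Z\to T^n$. The composition $T^n\to Z\to T^n$ is an isomorphism on fundamental groups and hence a homotopy equivalence. So $\check H^n(Z)\neq0$ and $\dim X\geq n$.
\end{remark}

\begin{problem}
What is the least dimension bound in Theorem \ref{mainthm}? By \cite{CF}, it is at least $2$. Can a compact metric space of dimension less than $n$ be weakly homotopy equivalent to $S^n$? Is there a single bound that works for all simply connected finite complexes?
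\end{problem}

\end{document}
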